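\documentclass[a4paper,12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pole}{pole}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Supp}{Supp}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ls}{\leqslant}
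\newcommand{\gs}{\geqslant}

\begin{document}

\title[Singularities of $D$-simple rings]{On poles of differential operators and singularities of $D$-simple rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a normal domain, finitely generated over $\CC$, and $D_R$ its ring of differential operators. We prove that the elements of $D_R$, whatever their order, are logarithmic along the exceptional divisors of a model of $\Spec R$ produced by the minimal model program. When $R$ is $\QQ$-Gorenstein, it follows that the multiplier ideal of $R$ is stable under $D_R$, and hence that $R$ is log terminal if it is a simple $D_R$-module. With no assumption on the canonical class, we show that $R$ has rational singularities if $D_R$ is a simple ring. In dimension two, $R$ is a simple $D_R$-module exactly when it has quotient singularities. The proof bounds the duals of the thickenings of the diagonal one symmetric power at a time.
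\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a normal domain of dimension $d$, finitely generated over $\CC$, and let $D_R=\bigcup_n D^n_R$ be its ring of $\CC$-linear differential operators, filtered by order. The subject of this paper is the amount by which an operator in $D^n_R$ can lower the order of vanishing of a function along a divisor over $\Spec R$. We will see that along certain divisors it cannot lower it at all, however large $n$ is. This forces rings with many differential operators to have mild singularities.

We need some terminology to state the problem. An ideal $I$ is a \emph{$D$-ideal} if $\delta(I)\subseteq I$ for all $\delta\in D_R$, and $R$ is \emph{$D$-simple} if its only $D$-ideals are $0$ and $R$. This is the case when $D_R$ is a simple ring, since the annihilator of $R/I$ in $D_R$ is a two-sided ideal containing $I$. If $R$ is $\QQ$-Gorenstein, we write $A(P)$ for the log discrepancy of a prime divisor $P$ over $\Spec R$. The \emph{multiplier ideal} of $R$ is then
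$$\cJ(R)=\{f\in R\mid \ord_P(f)+A(P)>0\text{ for every }P\},$$
and $R$ is \emph{log terminal} (klt) if $\cJ(R)=R$. In general, $R$ is of \emph{klt type} if $(\Spec R,\Delta)$ is klt for some effective $\QQ$-divisor $\Delta$.

A link between these notions has long been expected. Bernstein, Gelfand, and Gelfand showed that the cone over a smooth plane cubic is not $D$-simple \cite{BGG}. Levasseur and Stafford proved that $D_R$ is simple for classical rings of invariants, and asked whether rational singularities are enough for this \cite{LS}. In positive characteristic, Smith proved that an $F$-finite $F$-split domain is $D$-simple if and only if it is strongly $F$-regular, which is the counterpart of klt \cite{Smi}. In characteristic zero, mild singularities do not imply $D$-simplicity: Mallory showed that the cone over a smooth cubic surface is a counterexample \cite{Mal}. What remains is the opposite implication.

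\begin{question}\label{mainQ}
Let $R$ be a normal domain, finitely generated over $\CC$.
\begin{enumerate}
\item If $R$ is $\QQ$-Gorenstein and $D$-simple, is it klt?
\item If $D_R$ is a simple ring, does $R$ have rational singularities?
\end{enumerate}
\end{question}

Van den Bergh proved that simplicity of $D_R$ makes $R$ Cohen--Macaulay \cite{VdB}. Mallory answered (1) for cones over smooth projective varieties embedded by a multiple of the canonical class \cite{Mal}, building on work of Hsiao \cite{Hsi}. Brenner, Jeffries, and N\'u\~nez-Betancourt have related results for rings of positive differential signature that are graded with an isolated singularity, or of dense $F$-pure type \cite{BJN}. All the results on (1) that we know of require a grading or an $F$-purity hypothesis.

Here we answer both parts affirmatively, in every dimension and with no condition on the singular locus.

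\begin{thm}\label{introSimple}
Let $R$ be a $D$-simple normal domain, finitely generated over $\CC$.
\begin{enumerate}
\item If $R$ is $\QQ$-Gorenstein, then it is klt. More generally, if the anticanonical algebra of $R$ is finitely generated, then $R$ is of klt type.
\item If $R$ is Cohen--Macaulay, and in particular if $D_R$ is a simple ring, then $R$ has rational singularities.
\item In every case, there is a small projective birational morphism $Y\to\Spec R$ with $Y$ $\QQ$-factorial and klt.
\end{enumerate}
\end{thm}

This comes from a statement about all normal rings (Theorem \ref{mainPoles}). Starting from a log resolution of $\Spec R$ with its reduced exceptional divisor, run the minimal model program over $\Spec R$ until no more divisors are contracted. We prove that
$$\ord_S(\delta f)\gs\ord_S(f)$$
for every exceptional divisor $S$ that survives, every $\delta\in D_R$, and every rational function $f$. A second consequence is the following.

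\begin{thm}\label{introMult}
If $R$ is normal and $\QQ$-Gorenstein, then $\cJ(R)$ is a $D$-ideal.
\end{thm}

The proof shares its use of thickenings with a method of Dao and Monta\~no \cite{DM}. To bound the lowest degree of the local cohomology of the thickenings $R/I^n$, they filter a thickening by symmetric powers of the conormal module and treat each layer by duality. Their bound is linear in $n$, with a slope read off from the dual of the conormal module. When the slope has the right sign, the bound does not depend on $n$ \cite[Corollary 2.6]{DM}. Our counterpart of $I$ is the ideal of the diagonal, so that the duals of the thickenings are the modules $D^n_R$, and degrees correspond to orders of vanishing along exceptional divisors. The estimate on each layer, which in \cite{DM} comes from Castelnuovo--Mumford regularity, is supplied here by a semipositivity theorem of Campana and P\u aun \cite{CP}.

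Two ideas are borrowed. For cones, the passage from operators to symmetric tensors is in \cite{Hsi}, and its combination with generic semipositivity is in \cite{Mal}. Without a grading, an operator may have poles along several divisors at once. We handle this with the minimal model program and the negativity lemma, following the example of the extension theorems for differential forms in \cite{GKKP}.

Section \ref{polesSec} contains the bound for poles. In Section \ref{simpleSec} we deduce the two theorems above, together with consequences for Bernstein--Sato polynomials and the differential signature. In Section \ref{surfSec} we determine all $D$-simple normal surfaces.

\section{Symmetric Powers on the Diagonal and Bounds for Poles}\label{polesSec}

Throughout, $X=\Spec R$ and $K$ is the fraction field of $R$. We assume $d\gs2$, as otherwise $X$ is smooth. Every $\delta\in D_R$ extends uniquely to a differential operator on $K$, which preserves all localizations of $R$. For singularities of pairs we follow \cite{KM}.

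Let $Z$ be smooth and $\Gamma$ a reduced simple normal crossing (snc) divisor on it. We denote by $\cD^n(Z,\Gamma)$ the left $\cO_Z$-module of operators generated by products of at most $n$ vector fields tangent to $\Gamma$. It is the dual of the $n$th thickening of the diagonal in the logarithmic product of $Z$ with itself, where the conormal bundle is $\Omega_Z(\log\Gamma)$. It is locally free, and its layers are
\begin{equation}\label{layers}
\cD^j(Z,\Gamma)/\cD^{j-1}(Z,\Gamma)\cong S^j\big(\Omega_Z(\log\Gamma)\big)^*\cong S^j\big(T_Z(-\log\Gamma)\big).
\end{equation}

\begin{Notation}
Let $P$ be a prime divisor on a normal variety with function field $K$, and $\cO_P$ its local ring. Choose \'etale coordinates $u,z_2,\ldots,z_d\in\cO_P$, with $u$ a uniformizer. An operator $\delta$ of order at most $n$ on $K$ has a unique expression
$$\delta=\sum_{|\alpha|\ls n}c_\alpha\,(u\partial_u)^{\alpha_1}\partial_{z_2}^{\alpha_2}\cdots\partial_{z_d}^{\alpha_d},\qquad c_\alpha\in K.$$
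We set $\pole_P(\delta)=\max\{0,\,-\min_\alpha\ord_P(c_\alpha)\}$. This does not depend on the coordinates, because the monomials above form a basis of the stalk of $\cD^n$ at $P$. We say $\delta$ is \emph{logarithmic along $P$} if $\pole_P(\delta)=0$. Since $u\partial_u$ and the $\partial_{z_i}$ preserve each $u^j\cO_P$, a logarithmic operator satisfies
\begin{equation}\label{noLoss}
\ord_P(\delta f)\gs\ord_P(f)\qquad\text{for every }f\in K.
\end{equation}
\end{Notation}

The model on which we work is given by the next lemma, which is a known consequence of \cite{BCHM}; see \cite[Theorem 2.3]{Fuj}. We recall the argument.

\begin{lemma}\label{model}
There is a projective birational morphism $\pi\colon Y\to X$, with reduced exceptional divisor $E$, such that
\begin{enumerate}
\item $Y$ is $\QQ$-factorial and $(Y,E)$ is dlt;
\item in $N^1(Y/X)$, the class of $K_Y+E$ is a limit of $\QQ$-divisors $L_j$, each having a multiple whose linear system is nonempty and has no fixed component.
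\end{enumerate}
\end{lemma}

\begin{proof}
Take a projective log resolution $W\to X$ with reduced exceptional divisor $E_W$. Run the $(K_W+E_W)$-minimal model program over $X$ with scaling of an ample divisor $N$. It produces $\QQ$-factorial dlt pairs $(Y_j,E_j)$, where $E_j$ is the reduced exceptional divisor of $Y_j\to X$, and numbers $\lambda_j\gs 0$ such that $K_{Y_j}+E_j+\lambda_jN_j$ is nef over $X$. No Mori fiber space occurs, as $W\to X$ is birational. If the program stops, then $K_Y+E$ is nef over $X$ on the last model, and (2) follows by adding small ample classes.

Otherwise, all steps from some $Y=Y_l$ on are flips. For rational $\lambda>0$, the divisor $E_W+\lambda N$ is $\QQ$-linearly equivalent to a big klt boundary. Termination with scaling for such boundaries \cite[Corollary 1.4.2]{BCHM} shows that $\lambda_j\to0$. For $j\gs l$, add a sufficiently small ample class to $K_{Y_j}+E_j+\lambda_jN_j$ to get an ample $\QQ$-divisor, and let $L_j$ be its transform on $Y$. Since $X$ is affine and $Y_j\dashrightarrow Y$ is an isomorphism in codimension one, these divisors satisfy (2).
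\end{proof}

We fix such a model and a very ample divisor $H$ on $Y$. Every component $S$ of $E$ is normal, and adjunction gives a log canonical pair $(S,\Delta_S)$ with $K_S+\Delta_S=(K_Y+E)|_S$. By a \emph{general fiber} of $S$ we mean an irreducible component $F$ of the fiber of $S\to\pi(S)$ over a very general point. It is a normal projective variety of dimension
$$e=d-1-\dim\pi(S)\gs1.$$
With $\Delta_F=\Delta_S|_F$, the pair $(F,\Delta_F)$ is log canonical. Each $L_j$ is $\QQ$-linearly equivalent to an effective divisor that does not contain $S$, and hence does not contain $F$. Therefore
\begin{equation}\label{psef}
K_F+\Delta_F=(K_Y+E)|_F\quad\text{is pseudoeffective.}
\end{equation}

We will use the negativity lemma in the following standard form.

\begin{lemma}\label{negativity}
Let $D\neq0$ be an effective $\QQ$-divisor supported on $E$. Then some component of $D$ has a general fiber $F$ with $(D\cdot H^{e-1}\cdot F)<0$, where $e=\dim F$.
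\end{lemma}

\begin{proof}
Let $c\ls d-2$ be the largest dimension of the image of a component of $D$. Embed $X$ in an affine space, and let $Y'\subseteq Y$ be the preimage of a very general affine subspace of codimension $c$. Then $Y'$ is normal, and it misses the components of $D$ whose image has dimension less than $c$. Thus $D|_{Y'}=\sum a_iF_i$ is nonzero, with $a_i>0$, and the $F_i$ are general fibers of components of $D$, all of dimension $e=d-c-1$.

Cutting $Y'$ with $e-1$ general members of $|H|$ gives a normal surface, which $\pi$ maps birationally onto its image. On this surface, $D$ restricts to a nonzero effective $\QQ$-Cartier divisor with contracted support. Its self-intersection is negative, by \cite[Lemma 3.40]{KM} applied on a resolution. This says that $\sum a_i(D\cdot H^{e-1}\cdot F_i)<0$.
\end{proof}

Next comes the estimate for a single layer. Suppose $F$ is smooth and projective, and $\Delta=\sum b_iP_i$ is a $\QQ$-divisor with snc support and $0\ls b_i\ls1$. On a Kawamata cover $\gamma\colon F_\Delta\to F$ adapted to $\Delta$ one has the \emph{orbifold cotangent bundle} $\gamma^*\Omega(F,\Delta)$. In local coordinates $y_i$ such that $\Delta=\sum b_i\{y_i=0\}$, it is generated by the pullbacks of the forms $y_i^{-b_i}dy_i$.

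\begin{thm}[{\cite[Theorem 1.3]{CP}}]\label{CPthm}
If $K_F+\Delta$ is pseudoeffective, then $c_1(Q)\cdot\gamma^*\alpha\gs0$ for every torsion-free quotient $Q$ of a tensor power of $\gamma^*\Omega(F,\Delta)$ and every movable curve class $\alpha$ on $F$.
\end{thm}

Now let $(F,\Delta)$ be any normal pair, $L$ a line bundle, and $\tau$ a rational section of $T_F^{\otimes N}\otimes L$. Let $P\subset F$ be a prime divisor with coefficient $b$ in $\Delta$, and choose coordinates at a general point of $P$ with $P=\{y_1=0\}$. We say $\tau$ is \emph{adapted at $P$} if the coefficient of each $\partial_{y_{i_1}}\otimes\cdots\otimes\partial_{y_{i_N}}$ in $\tau$ has order at least
$$b\cdot\#\{t\mid i_t=1\}$$
along $P$. In the situation of Theorem \ref{CPthm}, this says that $\gamma^*\tau$, seen as a map $\gamma^*\Omega(F,\Delta)^{\otimes N}\dashrightarrow\gamma^*L$, is regular over the generic point of $P$.

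\begin{lemma}\label{oneLayer}
Let $(F,\Delta)$ be a projective log canonical pair of dimension $e\gs1$, with $\Delta$ an effective $\QQ$-divisor and $K_F+\Delta$ pseudoeffective. If $T_F^{\otimes N}\otimes L$ has a nonzero rational section $\tau$ that is adapted at every prime divisor, then $(L\cdot H^{e-1})\gs0$ for every ample $H$.
\end{lemma}

\begin{proof}
If $N=0$, then $L$ is effective, so assume $N>0$. Let $\nu\colon F'\to F$ be a log resolution, and $\Delta'$ the sum of the strict transform of $\Delta$ and the reduced exceptional divisor. As $(F,\Delta)$ is log canonical, $K_{F'}+\Delta'-\nu^*(K_F+\Delta)$ is effective. Hence $K_{F'}+\Delta'$ is pseudoeffective.

For a large enough $\nu$-exceptional divisor $G$, the section $\tau$ of $T_{F'}^{\otimes N}\otimes\nu^*L(G)$ is adapted at every prime divisor of $F'$. It thus defines a nonzero map
$$\gamma^*\Omega(F',\Delta')^{\otimes N}\longrightarrow\gamma^*\big(\nu^*L(G)\big).$$
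Its image $Q$ has $c_1(Q)=\gamma^*(\nu^*L+G)-Z$ with $Z$ effective. The class $\alpha=(\nu^*H)^{e-1}$ is movable, with $G\cdot\alpha=0$ and $Z\cdot\gamma^*\alpha\gs0$. Theorem \ref{CPthm} now gives $\nu^*L\cdot\alpha\gs0$.
\end{proof}

The estimate in Lemma \ref{oneLayer} does not involve $N$. For this reason it passes from the layers to all the thickenings.

\begin{prop}\label{allLayers}
Let $\delta\in D_R$ and $D=\sum_S\pole_S(\delta)\,S$, where $S$ runs through the components of $E$. If $F$ is a general fiber of a component $S$ of $D$, and $e=\dim F$, then $(D\cdot H^{e-1}\cdot F)\gs0$.
\end{prop}

\begin{proof}
Let $n$ be the order of $\delta$ and $c=\dim\pi(S)$. We extract from $\delta$ a tensor on $F$, and check that Lemma \ref{oneLayer} applies to it.

\medskip
\noindent\emph{Step 1: Local charts.} We use the structure of dlt pairs in codimension two \cite[Proposition 16.6]{K+}; see also \cite[Section 9]{GKKP}. There is a closed set $B\subset S$, of codimension at least two in $S$, with the following property. Every point of $S\setminus B$ has an analytic neighborhood $U$ in $Y$ and a finite map $q\colon\tilde U\to U$, where $\tilde U\subseteq\CC^d$ has coordinates $u,w,z_3,\ldots,z_d$, the preimage of $S$ is $\tilde S=\{u=0\}$, and one of the following holds.
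\begin{enumerate}
\item[(a)] The map $q$ is an isomorphism, and $\tilde E:=q^{-1}(E)$ is $\{uw=0\}$.
\item[(b)] The map $q$ is the quotient by a cyclic group of order $r\gs1$, acting on $u$ and $w$ by faithful characters and trivially on the $z_i$, and $\tilde E=\{u=0\}$.
\end{enumerate}
In both cases $q$ is \'etale outside $\{u=w=0\}$. On $U$, the divisor $\Delta_S$ is the image of $\{u=w=0\}$, with coefficient $1$ in case (a) and $1-1/r$ in case (b). In particular, $S\setminus B$ and $\Supp\Delta_S\setminus B$ are smooth.

Since $F$ is general, $F\cap B$ has codimension at least two in $F$. By generic smoothness, the maps from $S\setminus B$ and from $\Supp\Delta_S\setminus B$ to $\pi(S)$ are submersions at their points on $F$. It follows that $\tilde S\to\pi(S)$ is a submersion along $\tilde F=q^{-1}(F)$. If the chart is centered at a point of $\Supp\Delta_F$, then so is its restriction to $\{w=0\}$. In that case, after changing the $z_i$ on $\tilde S$, we may assume that $c$ of them are pulled back from local coordinates of $\pi(S)$. If $z'$ denotes the remaining ones, then $(w,z')$ are coordinates on $\tilde F$. The coordinates on $F$ are $(w,z')$ in case (a), and $(y,z')$ with $y=w^r$ in case (b).

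\medskip
\noindent\emph{Step 2: The leading layer of $\delta$.} Let $Y_0$ be the open subset of $Y\setminus B$ where $(Y,E)$ is snc. Its complement has codimension at least two in $Y$. At the generic point of a prime divisor not contained in $E$, the map $\pi$ is an isomorphism onto a smooth point of $X$, so $\delta$ is regular there. By the definition of $D$, the operator $\delta$ is therefore a section of the vector bundle
$$\cO_{Y_0}(D)\otimes\cD^n(Y_0,E).$$
This section does not vanish identically on $S$, because the coefficient of $S$ in $D$ is the exact order of the pole. Hence its restriction to $F_0=F\cap Y_0$ is nonzero.

Write $\Gamma=(E-S)|_{S\cap Y_0}$. On $F_0$ we have exact sequences of vector bundles
$$0\to\cO_{F_0}\to T_Y(-\log E)|_{F_0}\to T_S(-\log\Gamma)|_{F_0}\to0,$$
$$0\to T_{F_0}(-\log\Gamma)\to T_S(-\log\Gamma)|_{F_0}\to\cO_{F_0}^{\,c}\to0.$$
The first begins with the canonical section $u\partial_u$. The second ends with the differential of $S\to\pi(S)$, after a choice of basis for the tangent space of $\pi(S)$ at the point $\pi(F)$. Together with \eqref{layers}, they give a filtration of $\cD^n(Y_0,E)|_{F_0}$ by subbundles, in which every quotient is a direct sum of copies of some $S^l(T_{F_0}(-\log\Gamma))$.

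Twist by $\cO(D)$, take the smallest step of the filtration that contains $\delta|_{F_0}$, and project to a summand of its quotient in which $\delta$ has nonzero image. We obtain, for some $0\ls l\ls n$, a section
$$0\neq\sigma\in H^0\big(F_0,\ S^l(T_{F_0}(-\log\Gamma))\otimes\cO(D)\big).$$
Choose $m>0$ such that $mD$ is Cartier, and put $L=\cO_Y(mD)|_F$. Since we are in characteristic zero, $S^l(T_F)\subseteq T_F^{\otimes l}$ on the smooth locus. Thus $\tau=\sigma^{\otimes m}$ is a nonzero rational section of $T_F^{\otimes lm}\otimes L$.

\medskip
\noindent\emph{Step 3: The tensor $\tau$ is adapted.} A general point of any prime divisor of $F$ lies outside $B$. If it lies outside $\Supp\Delta_F$, then it is in $F_0$ and $\tau$ is regular there. If it is of type (a), then it is again in $F_0$. There $T_{F_0}(-\log\Gamma)$ is generated by $w\partial_w$ and the $\partial_{z'}$, which is the required condition for the coefficient $1$.

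There remains a chart of type (b) with $r>1$. The map $q$ is \'etale over $Y_0$, and the complement of $q^{-1}(Y_0)$ has codimension at least two in $\tilde U$. By Hartogs' theorem, $\delta$ lifts to a section of the vector bundle $\cO(q^*D)\otimes\cD^n(\tilde U,\tilde E)$ on all of $\tilde U$.

By Step 1, the two exact sequences of Step 2 also exist on $\tilde F$, with $\Gamma=0$. They define a filtration of $\cD^n(\tilde U,\tilde E)|_{\tilde F}$ by subbundles, and a decomposition of its quotients. On the dense open set $q^{-1}(F_0)$ these are the pullbacks of the ones on $F_0$. A section that lies in a subbundle on a dense open set lies in it everywhere. Hence $q^*\sigma$ extends to a holomorphic section of $S^l(T_{\tilde F})\otimes\cO(q^*D)$, and $q^*\tau$ extends to a holomorphic section of $T_{\tilde F}^{\otimes lm}\otimes q^*L$.

Now $\partial_w=rw^{r-1}\partial_y$. Consequently, the coefficient in $\tau$ of a monomial with $s$ factors $\partial_y$ pulls back to a multiple of $w^{(r-1)s}$. Its order along $\{y=0\}$ is then at least $s(1-1/r)$, so $\tau$ is adapted.

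\medskip
By \eqref{psef}, Lemma \ref{oneLayer} applies to $\tau$, and it gives $m(D\cdot H^{e-1}\cdot F)\gs0$.
\end{proof}

We can now prove the result on which the rest of the paper depends.

\begin{thm}\label{mainPoles}
Let $R$ be a normal domain, finitely generated over $\CC$, and let $(Y,E)$ be as in Lemma \ref{model}. Then every $\delta\in D_R$ is logarithmic along every component $S$ of $E$. In particular,
$$\ord_S(\delta f)\gs\ord_S(f)\qquad\text{for every }f\in K.$$
\end{thm}

\begin{proof}
If the divisor $D=\sum_S\pole_S(\delta)\,S$ were nonzero, Lemma \ref{negativity} would contradict Proposition \ref{allLayers}. The inequality is \eqref{noLoss}.
\end{proof}

\begin{cor}\label{centers}
For every component $S$ of $E$ and every real $\lambda\gs0$, the ideal
$$\{f\in R\mid\ord_S(f)>\lambda\}$$
is a nonzero proper $D$-ideal.
\end{cor}

\begin{proof}
It is stable by Theorem \ref{mainPoles}. It does not contain $1$, and it contains a power of the ideal of $\pi(S)$.
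\end{proof}

The next example shows that $Y$ cannot be replaced by a resolution, even a minimal one.

\begin{example}
Let $R=\CC[x^2,xy,y^2]$, and let $S$ be the exceptional curve of the minimal resolution $W$. The operator $\partial_x^2\in D_R$ sends $x^2$ to $2$, so it lowers $\ord_S$. Here $(K_W+S)\cdot S=-2$, and the program in Lemma \ref{model} contracts $S$.
\end{example}

\section{Multiplier Ideals and $D$-Simple Rings}\label{simpleSec}

In this section we answer Question \ref{mainQ}. We keep the model $\pi\colon(Y,E)\to X$ of Lemma \ref{model}.

Recall that differential operators on $K$ act on the right on the rational top forms $\Omega^d_K$. In coordinates, $(f\,dz)\cdot\delta=\delta^\dagger(f)\,dz$, where $\delta^\dagger$ is the formal adjoint. An operator that is regular at a prime divisor preserves the forms that are regular there. Thus the canonical module $\omega_R$, which consists of the forms regular in codimension one on $X$, is a right $D_R$-module. It contains the \emph{multiplier module} $H^0(W,\omega_W)$, where $W\to X$ is any resolution. The following includes Theorem \ref{introMult}.

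\begin{thm}\label{mainMult}
Let $R$ be a normal domain, finitely generated over $\CC$.
\begin{enumerate}
\item The multiplier module is a right $D_R$-submodule of $\omega_R$.
\item If $R$ is $\QQ$-Gorenstein, then $A(S)\ls0$ for every component $S$ of $E$, and
\begin{equation}\label{multFormula}
\cJ(R)=\{f\in R\mid\ord_S(f)>-A(S)\text{ for every component $S$ of }E\}.
\end{equation}
In particular, $\cJ(R)$ is a $D$-ideal.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Since $(Y,E)$ is dlt, $Y$ has rational singularities \cite[Theorem 5.22]{KM}. The multiplier module is therefore $H^0(Y,\omega_Y)$, the module of forms regular at every prime divisor of $Y$. By Theorem \ref{mainPoles}, each $\delta\in D_R$ is regular at every such divisor.

(2) We have $K_Y+E=\pi^*K_X+G$, with $G=\sum_SA(S)S$. Write $G=G^+-G^-$, with $G^+$ and $G^-$ effective and without common components. If $F$ is a general fiber of a component of $G^+$, then $G^+|_F\equiv(K_Y+E)|_F+G^-|_F$ is pseudoeffective by \eqref{psef}. Lemma \ref{negativity} gives $G^+=0$.

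The inclusion $\subseteq$ in \eqref{multFormula} is clear. Let $f\neq0$ belong to the right side, and set $\Theta=E-G-\divi_Y(f)$. The coefficient of a component $S$ of $E$ in $\Theta$ is $1-A(S)-\ord_S(f)<1$, and no other coefficient is positive. Hence $\Theta\ls(1-\varepsilon)E$ for some small rational $\varepsilon>0$. The pair $(Y,(1-\varepsilon)E)$ is klt, because $(Y,E)$ is $\QQ$-factorial and dlt. So all log discrepancies of $(Y,\Theta)$ are positive. As $K_Y+\Theta=\pi^*K_X-\divi_Y(f)$, the log discrepancy of a divisor $P$ is $A(P)+\ord_P(f)$. Thus $f\in\cJ(R)$.

The last assertion follows from \eqref{multFormula} and Corollary \ref{centers}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introSimple}]
Since $R$ is $D$-simple, Corollary \ref{centers} forces $E=0$. Then $\pi$ is small and $Y$ is $\QQ$-factorial and klt, which is (3).

For (2), smallness of $\pi$ gives $H^0(Y,\omega_Y)=\omega_R$, so the multiplier module is all of $\omega_R$. If $R$ is Cohen--Macaulay, this means that it has rational singularities \cite[Lemma 5.12]{KM}.

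We recall Van den Bergh's argument that simplicity of $D_R$ implies the Cohen--Macaulay property. Suppose $\fp$ is a minimal prime of the non-Cohen--Macaulay locus. Then some $H^i_{\fp}(R_\fp)$ with $i<\dim R_\fp$ is nonzero and has finite length. The ring $D_R$ acts on it through the \v Cech complex. Its annihilator in $D_R$ is a proper two-sided ideal containing a power of $\fp$, so $D_R$ is not simple.

If $R$ is $\QQ$-Gorenstein, then $\cJ(R)=R$ by \eqref{multFormula}. This is the first part of (1). Assume now that the anticanonical algebra is finitely generated, and let
$$X'=\Proj\bigoplus_{j\gs0}H^0\big(X,\cO_X(-jK_X)\big).$$
Then $X'$ is normal, $X'\to X$ is small, and $-K_{X'}$ is $\QQ$-Cartier and ample over $X$ \cite[Lemma 6.2]{KM}.

We claim that $X'$ is klt. If not, it has an affine open subset $\Spec R'$ that is not klt. By \eqref{multFormula}, the model of Lemma \ref{model} for $R'$ has an exceptional divisor $S$. The localizations of $R'$ at its height one primes are localizations of $R$, and their intersection is $R'$. Hence $D_R\subseteq D_{R'}$. By Theorem \ref{mainPoles} for $R'$, the ideal $\{f\in R\mid\ord_S(f)>0\}$ is a $D$-ideal of $R$. It is proper, and it is nonzero because $\ord_S$ is nontrivial on $K$. This contradiction proves the claim.

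Finally, let $\Delta'$ be $1/j$ times a general member of $|-jK_{X'}|$, for $j$ large and divisible. Then $(X',\Delta')$ is klt and $K_{X'}+\Delta'\sim_\QQ0$. If $\Delta$ is the image of $\Delta'$ on $X$, then $K_X+\Delta\sim_\QQ0$ and its pullback is $K_{X'}+\Delta'$. So $(X,\Delta)$ is klt.
\end{proof}

A \emph{Bernstein--Sato equation} for $0\neq f\in R$ is an identity $\delta(s)f^{s+1}=b(s)f^s$, valid for all integers $s$, with $\delta(s)\in D_R[s]$ and $0\neq b(s)\in\CC[s]$. Such equations exist in direct summands of polynomial rings \cite{AHN}. The next result shows that they cannot exist for all $f$ in a $\QQ$-Gorenstein ring that is not klt.

\begin{cor}
Let $R$ be normal and $\QQ$-Gorenstein, and let $0\neq f\in R$ lie in a minimal prime of $\cJ(R)$. Then $f$ satisfies no Bernstein--Sato equation, and $R_f$ is not a finitely generated $D_R$-module.
\end{cor}

\begin{proof}
By \eqref{multFormula}, the zero set of $\cJ(R)$ is $\pi(E)$. So $\ord_S(f)>0$ for some component $S$ of $E$. By Theorem \ref{mainPoles}, $\ord_S(\delta f^{s+1})>\ord_S(f^s)$ for every $\delta\in D_R$ and every integer $s$. This rules out an equation at any $s$ with $b(s)\neq0$. Moreover, $\ord_S$ is bounded below on each finitely generated $D_R$-submodule of $R_f$, but not on $R_f$.
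\end{proof}

For a maximal ideal $\fm$, let $\fm^{\langle n\rangle}=\{f\in R\mid\delta(f)\in\fm\text{ for all }\delta\in D_R^{n-1}\}$. The \emph{differential signature} of $R$ at $\fm$, introduced in \cite{BJN}, is
$$\limsup_{n\to\infty}\frac{d!\,\dim_\CC R/\fm^{\langle n\rangle}}{n^d}.$$

\begin{cor}
If $R$ is normal and $\QQ$-Gorenstein, and has positive differential signature at $\fm$, then $R$ is klt at $\fm$.
\end{cor}

\begin{proof}
If $\cJ(R)\subseteq\fm$, then $\cJ(R)+\fm^n\subseteq\fm^{\langle n\rangle}$ by Theorem \ref{mainMult}. Since $\cJ(R)\neq0$, this gives $\dim_\CC R/\fm^{\langle n\rangle}=O(n^{d-1})$.
\end{proof}

\begin{example}\label{hypersurface}
Let $R=\CC[x_0,\ldots,x_d]/(g)$ be a normal domain, where $g$ has multiplicity at least $d+1$ at the origin. Blowing up the origin shows that the pair $(\CC^{d+1},\divi g)$ is not plt. By inversion of adjunction \cite[Theorem 5.50]{KM}, $R$ is not klt at the origin. Hence $R$ is not $D$-simple. Neither homogeneity of $g$ nor any further condition on its singular locus is needed.
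\end{example}

Normality is essential for these results, as the following example shows.

\begin{example}
The ring $R=\CC[t^2,t^3]$ is Gorenstein and does not have rational singularities, but $D_R$ is simple \cite{SS}. The operator $\partial_t^2-2t^{-1}\partial_t$ belongs to $D_R$ and sends $t^2$ to $-2$. Its pole lies along a divisor of $\Spec R$ itself, to which Lemma \ref{negativity} does not apply.
\end{example}

\section{Normal Surfaces}\label{surfSec}

By Mallory's example, Theorem \ref{introSimple} has no converse in dimension three. In dimension two it does, and no hypothesis on the canonical class is required.

\begin{thm}\label{surfaces}
Let $R$ be a normal domain of dimension two, finitely generated over $\CC$. Then $R$ is $D$-simple if and only if $\Spec R$ has only quotient singularities.
\end{thm}

\begin{proof}
A small projective birational morphism between normal surfaces is an isomorphism. So if $R$ is $D$-simple, it is klt by Theorem \ref{introSimple} (3). The klt surface singularities are the quotient singularities \cite[Proposition 4.18]{KM}.

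The converse is the familiar argument for direct summands (compare \cite{Smi}). Suppose $I$ is a nonzero $D$-ideal contained in a maximal ideal $\fm$, and write the $\fm$-adic completion as $\hat R=\CC[[x,y]]^G$ with $G$ finite. Pick $0\neq f\in I$, and an operator $\partial$ with constant coefficients such that $\partial f$ is a unit in $\CC[[x,y]]$. Composing $\partial$ with the Reynolds operator gives a differential operator $\delta\colon R\to\hat R$, say of order $n$, such that $\delta(f)$ is a unit.

Let $P^n$ be the module of principal parts of order $n$ of $R$. It is finitely presented and $\hat R$ is flat, so
$$\delta\in\Hom_R(P^n,\hat R)=\hat R\otimes_RD^n_R.$$
Therefore $\delta(f)\in I\hat R\subseteq\fm\hat R$, a contradiction.
\end{proof}

\begin{example}
Let $R=\CC[x,y,z]/(xyz+x^4+y^4+z^4)$ and $\fm=(x,y,z)$. The origin is the only singular point. It is a cusp singularity, so it is not quasi-homogeneous. By Example \ref{hypersurface}, $\cJ(R)$ is $\fm$-primary, and so $E\neq0$ and $\pi(E)=\{\fm\}$. Corollary \ref{centers} shows that $\delta(\fm)\subseteq\fm$ for every $\delta\in D_R$, just as for the cubic cone of \cite{BGG}.
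\end{example}

We close with a case that our argument leaves open.

\begin{remark}
Let $R$ be normal and $D$-simple, of dimension at least three, and suppose its anticanonical algebra is not finitely generated. Parts (2) and (3) of Theorem \ref{introSimple} apply to $R$, but we have not shown that $R$ is of klt type. Nor have we shown that it is Cohen--Macaulay, unless $D_R$ is simple. The proof of part (1) needs a small model on which the anticanonical class is ample, and here there is none.
\end{remark}

\end{document}
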